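\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\DeclareMathOperator{\Sym}{Sym}

\newtheorem{dummy}{Dummy}

\numberwithin{dummy}{section}
\numberwithin{equation}{section}

\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[dummy]{Remark}

\begin{document}

\title[The class-breadth conjecture]%
{The class-breadth conjecture\\
  fails for every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The breadth of a finite $p$-group is the integer $b$ such that its largest conjugacy classes have $p^b$ elements.
The class-breadth conjecture predicts that the nilpotency class $c$ is at most $b+1$.
It is known to be false for $p=2$, and we disprove it for all odd primes.
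In fact, for every prime the difference $c-b$ is unbounded on three-generator $p$-groups of derived length three.
We also show that $c-b$ can exceed $b^{\alpha}$ for an exponent $\alpha>1/2$ depending on $p$.
Our construction resembles a cyclic grading of a modular Hamiltonian Lie algebra.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}\label{sec:introduction}

A finite $p$-group whose conjugacy classes are all small cannot be far from abelian,
and several classical problems ask for a quantitative form of this principle.
The relevant invariant is the {\em breadth} $b=b(G)$,
defined by letting $p^{b}$ be the largest size of a conjugacy class of $G$.
For example, Vaughan-Lee proved in~\cite{VL} that the derived subgroup has order at most $p^{b(b+1)/2}$.
The nilpotency class $c=c(G)$ obeys a much stronger bound.
In 1969 Leedham-Green, Neumann and Wiegold~\cite{LNW} showed that $c\le\frac{p}{p-1}\,b+1$,
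and their paper is the source of the {\em class-breadth conjecture,} according to which
\begin{equation}\label{eq:conjecture}
  c(G)\le b(G)+1
\end{equation}
for every finite $p$-group $G$.

There is a simple reason for expecting~\eqref{eq:conjecture}.
If some element of $G$ centralizes none of the factors $\gamma_i(G)/\gamma_{i+2}(G)$, for $1\le i<c$,
then it has at least $p^{c-1}$ conjugates.
Thus, a counterexample must be the union of its {\em two-step centralizers,}
and it takes at least $p+1$ proper subgroups to cover a $p$-group.
The conjecture also holds for metabelian groups, and when the breadth is small compared with $p$, see~\cite{LNW,Gal}.
For $p=2$ the general upper bound was improved by Cartwright~\cite{Car}, who obtained $c\le\frac{5}{3}\,b+1$.

The first counterexample, a $2$-group, was found by machine computation~\cite{Fel}.
Felsch, Neub\"user and Plesken~\cite{FNP} showed, by means of quotients of space groups,
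that $c-b$ is unbounded on $2$-groups.
Eick, Newman and O'Brien returned to the problem in~\cite{ENO}.
They found a counterexample of order $2^{19}$,
and showed that the analogous conjecture for nilpotent Lie algebras fails over every finite field.
However, they also verified the conjecture for all $3$-uniserial space groups of dimension up to $54$.
To our knowledge the conjecture has remained open for each odd prime.
The purpose of this paper is to disprove it for all of them.

Our construction has an analogue in graded Lie algebras of maximal class.
In contrast with the groups of the same name, these can have many distinct two-step centralizers,
as Caranti, Mattarei and Newman showed in~\cite{CMN} through a process which they called {\em inflation.}
The first insoluble examples were Shalev's loop algebras~\cite{Sha},
and Caranti and Mattarei gave a very concrete description of those in~\cite[Sections~5 and~6]{CM}.
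They arrange the divided power monomials of the Hamiltonian algebra $H(2:\mathbf{n};\omega_2)$ lexicographically,
so as to obtain a cyclic grading with one-dimensional components.
A derivation of degree one then runs through the monomials like a counter.
It differentiates with respect to the second variable until that is exhausted,
and then performs a carry into the first variable.

We apply a similar device to a module for a $p$-group.
The counter becomes a cyclic permutation of $q=p^k$ copies of a module, and the carry becomes an automorphism $\sigma$ of order $p$.
This places $q$ composition series into a single chain, and so multiplies their length by $q$.
An element which involves no permutation and no carry
has a conjugacy class which falls short of that length once in each of the $q$ copies.
The difficulty is to make the conjugacy classes of all the other elements small as well.
We achieve this by choosing a linear group of very small order,
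in which one maximal subgroup acts uniserially while all the elements outside it have order $p$.
Dihedral groups have this property for $p=2$.
For an arbitrary prime we use units of norm one in a truncated polynomial ring of characteristic $p$,
rather than the point group of a space group.

The paper is organized as follows.
Section~\ref{sec:generalities} collects the elementary facts on wreath products and uniserial modules which we need,
and no further background is required for the proofs.
In Section~\ref{sec:affine} we study the linear group just mentioned, together with its translations.
In Section~\ref{sec:inflation} we define a version of inflation for groups,
which depends on a permutation group with carries, called a {\em frame,}
and we estimate the class and the breadth of the result.

The simplest frames are cyclic, and they suffice to settle the conjecture.
In Theorem~\ref{thm:main} we obtain, for every prime $p$ and every $k\ge 1$,
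a three-generator $p$-group of derived length at most three with
\[
  c-b\ge p^k-k-1.
\]
Since metabelian groups satisfy~\eqref{eq:conjecture}, the derived length cannot be lowered.
We make the connection with the grading of~\cite{CM} explicit in Remark~\ref{rem:grading}.

The lower bound for $c-b$ which we obtain from cyclic frames grows a little more slowly than $\sqrt{b}$.
In Section~\ref{sec:another} we show that the square root is not a barrier.
By composing frames, and imposing a covering by $p+1$ maximal subgroups at regular intervals,
we prove in Theorem~\ref{thm:exponent} that for each $\alpha<2p/(4p-1)$
there are infinitely many $p$-groups with $c>b+b^{\alpha}$.
We know of no earlier result of this strength, even for $p=2$.
We do not determine the true order of growth of $c-b$.
In particular, we leave open whether $c\le b+o(b)$ for fixed $p$.

\section{Generalities about wreath products and uniserial modules}\label{sec:generalities}

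Throughout the paper $p$ is an arbitrary prime, and logarithms are taken to the base $p$.
All groups, sets and modules are finite, modules are over the field $\F_p$, and groups act on the left.
We count fixed points among the cycles of a permutation.

Let $K$ be a group and $\Omega$ a set.
An element $g$ of the wreath product $K\wr\Sym(\Omega)$ consists of a permutation $s$ of $\Omega$
and of {\em coordinates} $g_\omega\in K$, for $\omega\in\Omega$.
Our convention is that, whenever $K$ acts on a set $X$, the wreath product acts on $X\times\Omega$ by
\[
  g(x,\omega)=(g_\omega x,s\omega).
\]
We refer to the cycles of $s$ as the cycles of $g$ on $\Omega$.
In each of them, say $C$ of length $\ell$, we choose a point $\omega$ and form the {\em cycle product}
\[
  g_C=g_{s^{\ell-1}\omega}\cdots g_{s\omega}\,g_\omega\in K.
\]
A different choice of $\omega$ replaces $g_C$ with a conjugate.
The following facts are standard.

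\begin{lemma}\label{lemma:cycles}
Let $g\in K\wr\Sym(\Omega)$.
\begin{enumerate}
\item If $H$ is a normal subgroup of $K$, the centralizer of $g$ in $H^\Omega$ has order
$\prod_C|C_H(g_C)|$, where $C$ ranges over the cycles of $g$ on $\Omega$.
\item If $K$ acts on $X$, and $\omega$ is the point chosen in $C$,
then intersecting with $X\times\{\omega\}$ gives a bijection
from the cycles of $g$ on $X\times C$ to the cycles of $g_C$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element $h$ of $H^\Omega$ commutes with $g$ exactly when
$h_{s\omega}=g_\omega h_\omega g_\omega^{-1}$ for all $\omega$.
Hence its coordinates on $C$ are determined by the coordinate at the chosen point,
which can be any element of $H$ commuting with $g_C$.
As to the second assertion, every cycle of $g$ on $X\times C$ meets $X\times\{\omega\}$,
and first returns there after $|C|$ steps, which have the effect of applying $g_C$.
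\end{proof}

A module $V$ for a $p$-group $G$ is {\em uniserial} if its submodules form a chain
$V=V_0>V_1>\dots>V_n=0$.
Since irreducible modules for $G$ are trivial, we then have $n=\dim(V)$ and $[V_j,G]=V_{j+1}$ for $j<n$.
In particular, if $V$ is an elementary abelian normal subgroup of $G$ which is uniserial under conjugation,
then $\gamma_n(G)\ge V_{n-1}\neq 0$, and so
\begin{equation}\label{eq:class}
  c(G)\ge\dim(V).
\end{equation}
If $V$ is uniserial for a subgroup of $G$ then it is uniserial for $G$, with the same submodules.
For example, a permutation module $\F_p^\Omega$ is uniserial as soon as some element of $G$ has a single cycle on $\Omega$.
In fact, $|\Omega|$ is then a power of $p$, and that element acts as a single Jordan block.
Note also that $\F_p^\Omega$ can only be uniserial if $G$ is transitive on $\Omega$.

\begin{lemma}\label{lemma:uniserial}
Let $V$ be a module for a $p$-group $K$, and suppose that $V$ is uniserial for a normal subgroup $H$.
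Let $G$ be a $p$-subgroup of $K\wr\Sym(\Omega)$ which contains $H^\Omega$,
and for which the permutation module $\F_p^\Omega$ is uniserial.
Then $V^\Omega$ is uniserial for $G$.
\end{lemma}

\begin{proof}
Let $V_0>\dots>V_n$ be the submodules of $V$.
The subspaces $T_j=V_j^\Omega$ are submodules for $G$.
Each $T_j/T_{j+1}$ is isomorphic with $\F_p^\Omega$, and hence is uniserial.
Therefore, it suffices to show that a submodule $U$ which is contained in $T_j$ but not in $T_{j+1}$ must contain $T_{j+1}$.

Choose $v\in U$ and $\omega\in\Omega$ with $v_\omega\notin V_{j+1}$.
Then $v_\omega$ generates $V_j$ as a module for $H$,
and so the vectors $(h-1)v_\omega$, for $h\in H$, span $[V_j,H]=V_{j+1}$.
By applying to $v$ the copy of $H$ in position $\omega$
we see that $U$ contains the copy of $V_{j+1}$ in position $\omega$.
The conclusion follows because $G$ is transitive on $\Omega$.
\end{proof}

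\section{A group of affine transformations}\label{sec:affine}

Fix an integer $m\ge 2$, and let $R=\F_p[t]/(t^{p^m})$.
The substitution $t\mapsto t/(1+t)$ defines a ring automorphism $\sigma$ of $R$.
We have $\sigma^j(t)=t/(1+jt)$, and hence $\sigma$ has order $p$.

Let $N$ be the group of units of $R$ generated by the elements $1+at$, for $a\in\F_p^\ast$.
It is an abelian group with $p-1$ generators, each of order dividing $p^m$.
Hence
\begin{equation}\label{eq:lambda}
  |N|=p^\lambda,\qquad\text{with $\lambda\le(p-1)m$.}
\end{equation}
Thus, $\lambda$ is only logarithmic in the dimension of $R$.
The formula
\[
  \sigma^j(1+at)=\frac{1+(a+j)t}{1+jt}
\]
shows that $N$ is invariant under $\sigma$.
Furthermore, when $j$ ranges over $\F_p$ the numerators are a permutation of the denominators.
Consequently,
\begin{equation}\label{eq:norm}
  \prod_{j\in\F_p}\sigma^j(u)=1
  \qquad\text{for all $u\in N$.}
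\end{equation}

Let $K_m$ be the $p$-group of all permutations of $R$ of the form
\[
  r\mapsto u\,\sigma^a(r)+v,
  \qquad\text{with $u\in N$, $a\in\F_p$ and $v\in R$.}
\]
The permutation determines $v$, $u$ and $a$, as one sees by evaluating it at $0$, $1$ and $t$.
Assigning $a$ to it gives an epimorphism $\varphi:K_m\to\F_p$,
whose kernel $H$ has order $p^{p^m+\lambda}$.
We identify $R$ with the normal subgroup of translations,
on which the above element acts by conjugation as its linear part $u\sigma^a$.

\begin{lemma}\label{lemma:affine}
The module $R$ is uniserial for $H$.
For $g\in K_m$ we have
\[
  \log|C_H(g)|\ge
  \begin{cases}
    \lambda+1 & \text{if $\varphi(g)=0$,}\\
    p^{m-1}   & \text{if $\varphi(g)\neq 0$.}
  \end{cases}
\]
\end{lemma}

\begin{proof}
A subspace of $R$ which is invariant under multiplication by $1+t$ is an ideal,
and the ideals of $R$ form a chain.

Since $N$ is abelian and acts trivially on $R/tR$, the derived subgroup of $H$ is contained in $tR$.
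Hence the conjugacy classes of $H$ have at most $p^{p^m-1}$ elements, which gives the first inequality.

If $\varphi(g)=a\neq 0$, the linear part $A=u\sigma^a$ of $g$ satisfies
\[
  A^p=u\,\sigma^a(u)\cdots\sigma^{(p-1)a}(u)\,\sigma^{pa}=1,
\]
according to~\eqref{eq:norm}.
Hence $(A-1)^p=0$, and the kernel of $A-1$ has dimension at least $\dim(R)/p=p^{m-1}$.
That kernel is $C_R(g)$, a subgroup of $C_H(g)$.
\end{proof}

\section{Inflation of marked groups}\label{sec:inflation}

By a {\em marked group} we mean a $p$-group $K$ together with an epimorphism $\varphi$ onto the additive group $\F_p$.
The group $K_m$ is an example.
We will combine several copies of a marked group according to a pattern of the following kind.

\begin{definition}\label{def:frame}
A {\em frame} on a set $\Omega$ is a $p$-subgroup $\Gamma$ of $\F_p\wr\Sym(\Omega)$
for which the permutation module $\F_p^\Omega$ is uniserial.
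Its {\em degree} is $|\Omega|$.
The {\em inflation} $K\circ\Gamma$ of a marked group $K$ along $\Gamma$
is the preimage of $\Gamma$ under the epimorphism
$K\wr\Sym(\Omega)\to\F_p\wr\Sym(\Omega)$
induced by $\varphi$.
\end{definition}

Thus, $K\circ\Gamma$ is a $p$-group, with a normal subgroup $(\ker\varphi)^\Omega$ and quotient $\Gamma$.

Let $\gamma$ be an element of a frame $\Gamma$.
We call a cycle $C$ of $\gamma$ on $\Omega$ {\em active} if $\gamma_C\neq 0$,
that is, if the coordinates of $\gamma$ along $C$ have nonzero sum.
We denote the number of active cycles by $a(\gamma)$.
The {\em support} of $\gamma$ is the set of those $\omega\in\Omega$
which are moved by $\gamma$ or satisfy $\gamma_\omega\neq 0$,
and we denote its size by $w(\gamma)$.
We say that $\Gamma$ has {\em spread at most} $\kappa$ if
\[
  w(\gamma)\le\kappa\,a(\gamma)
  \qquad\text{for all $\gamma\in\Gamma$.}
\]
If $g\in K\circ\Gamma$ has image $\gamma$ in $\Gamma$, then $C$ is active exactly when $\varphi(g_C)\neq 0$.

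It is often convenient to dispense with coordinates.
The group $\F_p\wr\Sym(\Omega)$ is the centralizer of the map $(z,\omega)\mapsto(z+1,\omega)$
in the symmetric group of $\F_p\times\Omega$.
Hence a frame can be specified as a group of permutations
which commute with a given fixed-point-free permutation of order $p$.
The cycles of the latter, which we call {\em fibres,} form the set $\Omega$.
By Lemma~\ref{lemma:cycles}, a cycle of $\gamma$ on $\Omega$ is active exactly when
the union of its fibres is a single cycle of $\gamma$.

\begin{theorem}\label{thm:estimate}
Let $\Gamma$ be a frame of degree $D$ and spread at most $\kappa$, and let $m\ge 2$ satisfy
\begin{equation}\label{eq:m}
  p^{m-1}\ge\kappa\bigl((p-1)m+1\bigr).
\end{equation}
Then the $p$-group $G=K_m\circ\Gamma$ satisfies
\[
  c(G)\ge Dp^m
  \qquad\text{and}\qquad
  b(G)\le Dp^m-D+\log|\Gamma|.
\]
In particular, $c(G)-b(G)\ge D-\log|\Gamma|$.
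\end{theorem}

\begin{proof}
The elementary abelian normal subgroup $R^\Omega$ of $G$ is uniserial,
by Lemmas~\ref{lemma:uniserial} and~\ref{lemma:affine}.
The bound on the class follows from~\eqref{eq:class}.

Now let $g\in G$ have image $\gamma$ in $\Gamma$.
Each of the $D-w(\gamma)$ points outside the support of $\gamma$ is a cycle whose product lies in $H$.
Each of the $a(\gamma)$ active cycles has its product outside $H$.
We apply Lemmas~\ref{lemma:cycles} and~\ref{lemma:affine}, disregarding any remaining cycles.
Since $p^{m-1}\ge\kappa(\lambda+1)$ by~\eqref{eq:lambda} and~\eqref{eq:m}, we find that
\begin{align*}
  \log|C_G(g)|
  &\ge(\lambda+1)\bigl(D-w(\gamma)\bigr)+p^{m-1}a(\gamma)\\
  &\ge(\lambda+1)\bigl(D-w(\gamma)+\kappa\,a(\gamma)\bigr)\\
  &\ge(\lambda+1)D.
\end{align*}
Subtracting this from $\log|G|=D(p^m+\lambda)+\log|\Gamma|$ gives the bound on the breadth.
\end{proof}

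Condition~\eqref{eq:m} holds for all sufficiently large $m$.
Hence the conjecture fails as soon as there is a frame of finite spread with $\log|\Gamma|\le D-2$.

\section{Inflation along a cyclic frame}\label{sec:cyclic}

Let $q=p^k$ with $k\ge 1$, and let $\Gamma$ be the group of translations of $\Z/pq\Z$.
We take the cosets of $q\Z/pq\Z$ as fibres, so that $\Omega=\Z/q\Z$.
Translation by $1$ has a single cycle on $\Omega$.
Hence $\Gamma$ is a frame of degree $q$, with $\log|\Gamma|=k+1$.

Every nontrivial subgroup of $\Z/pq\Z$ contains $q\Z/pq\Z$.
Therefore, the cycles of a nontrivial translation are unions of fibres,
which means that all its cycles on $\Omega$ are active.
In particular, $\Gamma$ has spread at most $q$.
Condition~\eqref{eq:m} with $\kappa=q$ holds for $m=2k+4$, for example,
because $p^{k+2}\ge 2k+4$.
According to Theorem~\ref{thm:estimate}, the group $G=K_m\circ\Gamma$ then satisfies $c(G)-b(G)\ge q-k-1$.

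The structure of $G$ is easy to describe.
We identify $(z,\omega)\in\F_p\times\Omega$ with $qz+\omega$, where $0\le\omega<q$.
Translation by $1$ then has a single nonzero coordinate, namely a carry in position $q-1$.
It lifts to the element $\xi$ of $G$ which induces $\omega\mapsto\omega+1$ on $\Omega$,
has coordinate $\sigma$ in position $q-1$, and has trivial coordinates elsewhere.
We have $\xi^q=(\sigma,\dots,\sigma)$, and $G$ is the semidirect product of $H^\Omega$ by $\langle\xi\rangle$.
The normal series $G>H^\Omega>R^\Omega>1$ has abelian factors.

Let $\eta$ and $\tau$ be the elements of $H^\Omega$ whose coordinates in position $0$ are
multiplication by $1+t$ and translation by $1$, respectively, and whose other coordinates are trivial.
The units $\sigma^j(1+t)=(1+(j+1)t)/(1+jt)$ generate $N$, and $1$ generates $R$ as a module for $N$.
Hence $\langle\xi^q,\eta,\tau\rangle$ contains the copy of $H$ in position $0$,
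and so $G=\langle\xi,\eta,\tau\rangle$.
This proves our main result.

\begin{theorem}\label{thm:main}
For every prime $p$ and every positive integer $k$ there is a finite $p$-group $G$,
generated by three elements and of derived length at most three, such that
\[
  c(G)-b(G)\ge p^k-k-1.
\]
In particular, the class-breadth conjecture is false for every prime,
and remains false if the constant $1$ in~\eqref{eq:conjecture} is replaced with any function of $p$.
\end{theorem}

\begin{rem}\label{rem:examples}
For $p\ge 5$ the choice $k=1$ and $m=4$ satisfies~\eqref{eq:m},
and gives a group of class at least $p^5$ and breadth at most $p^5-p+2$.
For $p=3$ we may take $k=2$ and $m=6$,
and obtain a group of class at least $6561$ and breadth at most $6555$.
We have made no attempt to find small examples.
When $p=2$ the group $N$ is cyclic and is inverted by $\sigma$,
and so $K_m/R$ is a dihedral group.
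\end{rem}

\begin{rem}\label{rem:grading}
The resemblance to the grading of~\cite{CM} becomes visible after a change of basis in $R^\Omega$.
For $0\le l<q$ let $y^{(l)}$ be the function $\omega\mapsto\binom{q-1-\omega}{l}$ from $\Omega$ to $\F_p$.
Then $\bar y=y^{(q-1)}$ is the characteristic function of the point $0$.
The products $t^jy^{(l)}$ form a basis of $R^\Omega$,
and assigning degree $qj-l$ to them gives a grading with one-dimensional components.
We have
\[
  (\xi-1)\,t^jy^{(l)}=
  \begin{cases}
    t^jy^{(l-1)} & \text{if $l>0$,}\\
    (\sigma(t^j)-t^j)\,\bar y & \text{if $l=0$,}
  \end{cases}
\]
and $(\eta-1)\,t^jy^{(l)}=(-1)^l\,t^{j+1}\bar y$.
If we regard the $y^{(l)}$ as divided powers, the parts of degree one of $\xi-1$ and $\eta-1$ are the derivation
\[
  \frac{\partial}{\partial y}-\bar y\,t^2\frac{\partial}{\partial t}
\]
and multiplication by $t\bar y$.
The former should be compared with the nonsingular derivation
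$\bar y\,\partial/\partial x+(1+\bar x\bar y)\,\partial/\partial y$
of $H(2:\mathbf{n};\omega_2)$ in~\cite[Section~5]{CM},
which has degree one when $x$ and $y$ are given the weights $-q$ and $-1$.
\end{rem}

\section{Another family of frames}\label{sec:another}

The spread of a cyclic frame is as large as its degree $D$.
Hence condition~\eqref{eq:m} forces $p^m>D$,
and the gap $D-\log|\Gamma|$ in Theorem~\ref{thm:estimate} is less than the square root of $Dp^m$.
To do better we need frames in which every element with large support has many active cycles.
In particular, no element may have a single cycle on $\Omega$, even though $\F_p^\Omega$ is uniserial.

\subsection{Composition of frames}\label{subsec:composition}
A {\em marked frame} is a frame $S$, on a set $\Delta$, together with an epimorphism $\varphi:S\to\F_p$
such that $\F_p^\Delta$ is uniserial for $\ker\varphi$.
If $\Gamma$ is a frame on $\Omega$, the inflation $S\circ\Gamma$ acts faithfully on $(\F_p\times\Delta)\times\Omega$
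and commutes with translation of the first coordinate.
Lemma~\ref{lemma:uniserial}, with $V=\F_p^\Delta$, shows that $S\circ\Gamma$ is a frame on $\Delta\times\Omega$.

\begin{lemma}\label{lemma:composition}
Let $S$ be a marked frame of degree $d$.
Suppose that $a(s)\ge 1$ for every nontrivial $s\in S$, and that $a(s)\ge\nu$ whenever $\varphi(s)\neq 0$.
Let $g\in S\circ\Gamma$ have image $\gamma$ in $\Gamma$,
and let $f$ be the number of points $\omega\in\Omega$ outside the support of $\gamma$ for which $g_\omega\neq 1$.
Then
\[
  a(g)\ge\nu\,a(\gamma)+f
  \qquad\text{and}\qquad
  w(g)\le d\,\bigl(w(\gamma)+f\bigr),
\]
where $a(g)$ and $w(g)$ refer to the frame $S\circ\Gamma$ on $\Delta\times\Omega$.
\end{lemma}

\begin{proof}
Apply the second part of Lemma~\ref{lemma:cycles} with $X=\Delta$ and with $X=\F_p\times\Delta$.
The two bijections are compatible with the projection which forgets the coordinate in $\F_p$.
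Hence the active cycles of $g$ in $\Delta\times C$ correspond to the active cycles of $g_C$,
and $a(g)=\sum_C a(g_C)$, where $C$ ranges over the cycles of $\gamma$ on $\Omega$.
Each active cycle of $\gamma$ contributes at least $\nu$ to this sum,
and each of the $f$ points contributes at least $1$.
The second inequality holds because the support of $g$ does not meet $\Delta\times\{\omega\}$
if $\omega$ is outside the support of $\gamma$ and $g_\omega=1$.
\end{proof}

\subsection{A marked frame obtained from a covering}\label{subsec:covering}
Let $Q$ be the group, of order $p^4$, of the permutations
\[
  s:z\mapsto(1+hp^2)z+e
  \qquad(h\in\F_p,\ e\in\Z/p^3\Z)
\]
of $\Z/p^3\Z$.
They commute with translation by $p^2$, whose cycles we take as fibres.
We define homomorphisms from $Q$ to $\F_p$ by $\varphi(s)=h$ and $\chi(s)=e+p\Z$.
The kernel of $\varphi$ contains translation by $1$,
and hence $Q$ is a marked frame on $\Z/p^2\Z$.

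\begin{lemma}\label{lemma:Q}
Let $s$ be a nontrivial element of $Q$.
If $\chi(s)\neq 0$ then $s$ has a single cycle on $\Z/p^2\Z$, and this is active.
If $\chi(s)=0$ then $a(s)\ge p$.
\end{lemma}

\begin{proof}
The element $s$ acts on $\Z/p^2\Z$ as translation by $e$.
When $p$ divides $\ell$ we have
\[
  s^\ell(z)=z+e\Bigl(\ell+hp^2\binom{\ell}{2}\Bigr)
  \qquad\text{for $z\in\Z/p^3\Z$.}
\]
If $e$ is a unit there is one cycle, of length $p^2$.
It is active because $p$ divides $\binom{p^2}{2}$, even for $p=2$, whence $s^{p^2}(z)=z+ep^2\neq z$.
If $e$ is a multiple of $p$ but not of $p^2$ there are $p$ cycles of length $p$,
and they are active because $s^p(z)=z+ep\neq z$.
Finally, if $e=e'p^2$ then $s$ fixes every point of $\Z/p^2\Z$, and $s(z)-z=(hz+e')p^2$.
Since $h$ and $e'$ do not both vanish modulo $p$, at least $p^2-p\ge p$ of these fixed points are active.
\end{proof}

Define frames $Q_j$ on $\Delta_j=(\Z/p^2\Z)^j$, for $1\le j\le p$,
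by setting $Q_1=Q$ and $Q_j=Q\circ Q_{j-1}$.
They come with epimorphisms $Q_j\to Q_{j-1}$,
and for $g\in Q_p$ we write $g^{(j)}$ for the image of $g$ in $Q_j$.
By Lemma~\ref{lemma:Q} we may apply Lemma~\ref{lemma:composition} to $Q$ with $\nu=1$.
We obtain
\begin{equation}\label{eq:monotone}
  a(g^{(1)})\le a(g^{(2)})\le\dots\le a(g^{(p)})=a(g).
\end{equation}
We also obtain $a(g)\ge 1$ for $g\neq 1$.
In fact, if $j$ is the first index with $g^{(j)}\neq 1$, then $a(g^{(j)})\ge 1$,
by Lemma~\ref{lemma:Q} if $j=1$, and because $f\ge 1$ otherwise.

Next we define $p+1$ homomorphisms from $Q_p$ to $\F_p$,
namely $\varphi(g)=\varphi(g^{(1)})$, $\chi_1(g)=\chi(g^{(1)})$, and
\[
  \chi_j(g)=\sum_{\omega\in\Delta_{j-1}}\chi\bigl(g^{(j)}_\omega\bigr)
  \qquad\text{for $2\le j\le p$,}
\]
where $g^{(j)}$ is viewed as an element of $Q\wr\Sym(\Delta_{j-1})$.
They are linearly independent.
This is clear for $\varphi$ and $\chi_1$,
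while for $j\ge 2$ the homomorphism $\chi_j$ factors through $Q_j$ but not through $Q_{j-1}$.
Hence
\[
  S=\{g\in Q_p\mid \chi_j(g)=\chi_1(g)+(j-1)\varphi(g)\ \text{for $2\le j\le p$}\}
\]
is a subgroup of index $p^{p-1}$ in $Q_p$, on which $\varphi$ and $\chi_1$ remain independent.
It is covered by the kernels of $\varphi,\chi_1,\dots,\chi_p$.

\begin{lemma}\label{lemma:S}
The group $S$, with the restriction of $\varphi$, is a marked frame of degree $d=p^{2p}$.
We have $a(g)\ge 1$ for every nontrivial $g\in S$, and $a(g)\ge p$ whenever $\varphi(g)\neq 0$.
The kernel $S_0$ of $\varphi$ in $S$ satisfies $\log|S_0|\le d-2$.
\end{lemma}

\begin{proof}
Suppose that $j\ge 2$ and that $g^{(j-1)}$ has a single cycle $C$ on $\Delta_{j-1}$.
Then the cycle product $g^{(j)}_C\in Q$ satisfies $\chi(g^{(j)}_C)=\chi_j(g)$.
As in the proof of Lemma~\ref{lemma:composition},
the cycles of $g^{(j)}$ on $\Delta_j$ correspond to those of $g^{(j)}_C$ on $\Z/p^2\Z$,
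and active cycles correspond to active cycles.
Lemma~\ref{lemma:Q} and induction now show that if $\chi_1(g),\dots,\chi_j(g)$ are all nonzero,
then $g^{(j)}$ has a single cycle on $\Delta_j$, which is active.

The group $S_0$ contains an element with $\chi_1(g)=\dots=\chi_p(g)=1$.
This has a single cycle on $\Delta_p$, and so $S$ is a marked frame.

We already know that $a(g)\ge 1$ for $g\neq 1$.
Let $g\in S$ satisfy $\varphi(g)\neq 0$.
Then $\chi_1(g),\dots,\chi_p(g)$ are the $p$ elements of $\F_p$ in some order, and we let $j$ be the index with $\chi_j(g)=0$.
If $j=1$ we put $s=g^{(1)}$.
If $j>1$ then $g^{(j-1)}$ has a single cycle $C$, which is active, and we put $s=g^{(j)}_C$.
In both cases $s\in Q$ satisfies $\varphi(s)\neq 0$ and $\chi(s)=0$.
Hence $a(g)\ge a(g^{(j)})=a(s)\ge p$, by~\eqref{eq:monotone} and Lemma~\ref{lemma:Q}.

Finally, the kernel of $Q_j\to Q_{j-1}$ is a direct product of $p^{2(j-1)}$ groups of order $p^3$.
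Therefore,
\[
  \log|Q_p|=1+3\,\frac{d-1}{p^2-1}\le d.
\]
Since $S_0$ has index $p^p$ in $Q_p$, we conclude that $\log|S_0|\le d-p\le d-2$.
\end{proof}

\subsection{Iteration}\label{subsec:iteration}
With $S$ and $d$ as in Lemma~\ref{lemma:S}, we set $\Gamma_1=S$ and $\Gamma_{n+1}=S\circ\Gamma_n$.
Then $\Gamma_n$ is a frame of degree $d^n$.
We claim that it has spread at most
\[
  \kappa_n=d^n/p^{n-1}=p^{(2p-1)n+1}.
\]
This holds for $n=1$ because every nontrivial element of $S$ has an active cycle.
Assume the claim for $\Gamma_n$, and let $g\in\Gamma_{n+1}$ have image $\gamma$ in $\Gamma_n$.
Lemma~\ref{lemma:composition} applies with $\nu=p$.
Since $\kappa_n\ge p$, it yields
\[
  w(g)\le d\,\bigl(\kappa_n\,a(\gamma)+f\bigr)
  \le\frac{d\kappa_n}{p}\,\bigl(p\,a(\gamma)+f\bigr)
  \le\kappa_{n+1}\,a(g),
\]
as desired.

The kernel of $\Gamma_{n+1}\to\Gamma_n$ is a direct product of $d^n$ copies of $S_0$.
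Hence
\[
  \log|\Gamma_n|=1+\frac{d^n-1}{d-1}\,\log|S_0|,
\]
and the last assertion of Lemma~\ref{lemma:S} implies that
\[
  d^n-\log|\Gamma_n|\ge\frac{d^n-1}{d-1}\ge d^{n-1}.
\]

Let $m_n$ be the least integer $m\ge 2$ which satisfies~\eqref{eq:m} with $\kappa=\kappa_n$.
For fixed $p$ we have $m_n=(2p-1)n+O(\log n)$ as $n$ tends to infinity.
According to Theorem~\ref{thm:estimate}, the group $G_n=K_{m_n}\circ\Gamma_n$ satisfies
\[
  c(G_n)-b(G_n)\ge p^{2p(n-1)}
  \qquad\text{and}\qquad
  b(G_n)\le d^n p^{m_n}=p^{(4p-1)n+O(\log n)}.
\]
The first inequality shows that the groups $G_n$ fall into infinitely many isomorphism classes,
and a comparison of the two exponents gives our final result.

\begin{theorem}\label{thm:exponent}
Let $p$ be any prime, and let $0<\alpha<2p/(4p-1)$.
Then there are infinitely many finite $p$-groups $G$ with
\[
  c(G)>b(G)+b(G)^{\alpha}.
\]
In particular, there is no prime $p$ for which the finite $p$-groups satisfy a bound of the form $c\le b+O(\sqrt{b})$.
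\end{theorem}

\begin{thebibliography}{LGNW69}

\bibitem[Car87]{Car}
M.~Cartwright, \emph{Class and breadth of a finite $p$-group},
Bull. London Math. Soc. \textbf{19} (1987), 425--430.

\bibitem[CM05]{CM}
A.~Caranti and S.~Mattarei, \emph{Gradings of non-graded Hamiltonian Lie algebras},
J. Aust. Math. Soc. \textbf{79} (2005), 399--440.

\bibitem[CMN97]{CMN}
A.~Caranti, S.~Mattarei, and M.~F. Newman, \emph{Graded Lie algebras of maximal class},
Trans. Amer. Math. Soc. \textbf{349} (1997), 4021--4051.

\bibitem[ENO06]{ENO}
B.~Eick, M.~F. Newman, and E.~A. O'Brien, \emph{The class-breadth conjecture revisited},
J. Algebra \textbf{300} (2006), 384--393.

\bibitem[Fel80]{Fel}
W.~Felsch, \emph{The computation of a counterexample to the class-breadth conjecture for $p$-groups},
The Santa Cruz Conference on Finite Groups, Proc. Sympos. Pure Math., vol.~37,
Amer. Math. Soc., Providence, RI, 1980, pp.~503--506.

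\bibitem[FNP81]{FNP}
W.~Felsch, J.~Neub\"user, and W.~Plesken,
\emph{Space groups and groups of prime-power order. IV. Counterexamples to the class-breadth conjecture},
J. London Math. Soc. (2) \textbf{24} (1981), 113--122.

\bibitem[Gal72]{Gal}
J.~A. Gallian, \emph{On the breadth of a finite $p$-group},
Math. Z. \textbf{126} (1972), 224--226.

\bibitem[LGNW69]{LNW}
C.~R. Leedham-Green, P.~M. Neumann, and J.~Wiegold, \emph{The breadth and the class of a finite $p$-group},
J. London Math. Soc. (2) \textbf{1} (1969), 409--420.

\bibitem[Sha94]{Sha}
A.~Shalev, \emph{Simple Lie algebras and Lie algebras of maximal class},
Arch. Math. (Basel) \textbf{63} (1994), 297--301.

\bibitem[VL74]{VL}
M.~R. Vaughan-Lee, \emph{Breadth and commutator subgroups of $p$-groups},
J. Algebra \textbf{32} (1974), 278--285.

\end{thebibliography}

\end{document}
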